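\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools,enumerate}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{assump}[thm]{Assumptions}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\ev}{ev}
\newcommand{\der}{\mathrm{der}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
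\newcommand{\cX}{\mathcal X}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\bT}{\mathbf T}
\newcommand{\bc}{\mathbf c}
\newcommand{\rbar}{\overline{\rho}}
\newcommand{\Hh}{\widehat H}

\title{Locally Smooth Geometric Lifts without Residual Hypotheses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\rbar$ be a mod $p$ Galois representation of a totally real field, valued in a reductive group. We prove that $\rbar$ has an odd, Hodge--Tate regular geometric lift with a given multiplier as soon as it has such lifts locally. Neither the prime $p$ nor the image of $\rbar$ is restricted. The lift can be chosen to ramify at every auxiliary prime, to be formally smooth at every prime of the ramification set, and to have trivial adjoint geometric Bloch--Kato Selmer group. This removes the conditions on the residual image, and the condition that $p$ be large, from theorems of Fakhruddin--Khare--Patrikis and of Nikoloski.
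\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Ramakrishna \cite{Ram02} showed that an odd two-dimensional mod $p$ Galois representation $\rbar$ can often be lifted to a geometric $p$-adic representation by Galois cohomology alone, if one permits ramification at some auxiliary primes. The doubling method of \cite{KLR05} and \cite{HR08} brought small images within reach. Fakhruddin, Khare and Patrikis \cite{FKP21,FKP22} then obtained lifting theorems for general reductive groups. Their theorems require $p$ to be large and impose conditions on the adjoint representation of $\rbar$. In particular, $H^0$ and $H^1$ of $\Gal(F(\rbar,\mu_p)/F)$ with coefficients in its Tate dual must vanish, which fails already for some representations into $\GL_2$. They conjecture that geometric lifts with large image exist without such conditions \cite[Conjecture D]{FKP22}, and they suggest how to define oddness so as to include $p=2$.

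A lift obtained in this way might be unramified at an auxiliary prime, and it is then a singular point of the local lifting ring. Khare and Ramakrishna \cite{KR03} found a way to force ramification for $\GL_2$, which Patrikis \cite{Pat17} extended to other groups. Nikoloski \cite{Nik24} carried it out under the hypotheses of \cite{FKP21}. He obtained lifts that are formally smooth at all primes of the ramification set, and deduced that their adjoint Bloch--Kato Selmer groups vanish. He points out that his proof does not reach the weaker hypotheses of \cite{FKP22}.

More recently, Nikoloski and Patrikis \cite{NP26} have extended \cite{FKP21,FKP22} to representations modulo $p^n$, and Emerton, Gee, Pan and Zhu \cite{EGPZ26} have constructed lifts on prescribed components for $\GL_2$ under Taylor--Wiles hypotheses. The work closest to ours in method is that of Luo \cite{Luo26}, who proves that every $\GL_n(k)$-valued representation of a global field has a finitely ramified lift to characteristic $0$. No condition from $p$-adic Hodge theory is imposed there, and the local lifts are constructed over rings $W(k)[\zeta_{p^r}]$ rather than prescribed.

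Let $p$ be any prime and $F$ a totally real field. Let $S$ be a finite set of places containing those above $p$ and $\infty$. Let $\cO_0$ be the ring of integers of a finite extension $E_0/\Q_p$, with residue field $k$. Let $G$ be a smooth affine group scheme over $\cO_0$ with $G^0$ split reductive and $G/G^0$ finite \'etale. Write $G^\der$ for the derived group of $G^0$ and $\fg^\der$ for its Lie algebra. Let $\rbar:\Gamma_{F,S}\to G(k)$ be any continuous homomorphism, and let $\mu:\Gamma_{F,S}\to (G/G^\der)(\cO_0)$ lift $\rbar \bmod G^\der$. Our only assumptions are local.

\begin{assump}\label{ass}
For each $v\in S$ there is a lift $\rho_v:\Gamma_v\to G(\cO_0)$ of $\rbar|_{\Gamma_v}$ with multiplier $\mu$, such that:
\begin{itemize}
\item if $v\mid p$, then $\rho_v$ is de Rham and Hodge--Tate regular;
\item if $v\mid\infty$, then $\rho_v$ is odd: $\dim H^0(\Gamma_v,\rho_v(\fg^\der_{E_0}))=\dim \mathrm{Flag}_{G^\der}$.
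\end{itemize}
\end{assump}

For odd $p$ the condition at infinity says that $\rbar$ is odd. For $p=2$ it is the condition suggested in \cite{FKP22}. For a finite place $v\nmid p$, let $R_v$ be the lifting ring of $\rbar|_{\Gamma_v}$ with multiplier $\mu$. For $v\mid p$, let $R_v$ be its potentially semistable quotient with the inertial and Hodge types of $\rho_v$.

\begin{theorem}[See \S\ref{sec:proofA}]\label{A}
Suppose that Assumptions \ref{ass} hold. Fix an integer $\nu\ge1$ and, for each finite $v\in S$, an irreducible component of $R_v[1/p]$ containing $\rho_v$. Then there are a finite set $T\supseteq S$, a finite extension $\cO'$ of $\cO_0$, and a geometric lift $\rho:\Gamma_{F,T}\to G(\cO')$ of $\rbar$ with multiplier $\mu$, such that:
\begin{enumerate}
\item $\rho|_{\Gamma_v}$ is a formally smooth point of $R_v[1/p]$ for every finite $v\in T$;
\item $\rho$ is ramified at every prime of $T\setminus S$;
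\item $\rho$ is odd, and for finite $v\in S$ a $\widehat{G^\der}(\cO')$-conjugate of $\rho|_{\Gamma_v}$ lies on the chosen component and is congruent to $\rho_v$ modulo $p^\nu$;
\item the Zariski closure of the image of $\rho$ contains $G^\der$.
\end{enumerate}
\end{theorem}

Up to enlarging $S$ and $\cO_0$, the assumptions are necessary for the existence of an odd, regular geometric lift with multiplier $\mu$. So Theorem \ref{A} is a local-global principle. It reduces the lifting assertion in \cite[Conjecture D]{FKP22}, over number fields, to the existence of local lifts with a suitable common multiplier. It also removes the exceptional case from \cite[Theorem B]{FKP22} when $p\ge5$: every odd reducible $\rbar:\Gamma_\Q\to\GL_2(k)$ is the reduction of a lattice in the representation of a newform (Corollary \ref{cor:GL2}).

\begin{theorem}[See Theorem \ref{thm:BK}]\label{B}
The lift in Theorem \ref{A} can be chosen so that the geometric Bloch--Kato Selmer group $H^1_g(\Gamma_{F,T},\rho(\fg^\der)[1/p])$ is zero.
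\end{theorem}

The proof has four stages. We first deform $\rbar$ in characteristic $p$ so that its image becomes large, and read the result as a lift over a highly ramified ring $\cO$, modulo a small power of the uniformizer. We then lift to arbitrary precision, adding primes at each step. Next we reduce the Selmer groups and pass to characteristic $0$. Finally we force ramification.

The plan of the first three stages is that of \cite{Luo26}, including the use of primes with diagonal inertia. It draws on Shafarevich's shrinking procedure \cite{SW98} and on the relative deformation theory of \cite{FKP21}. The last stage adapts \cite{KR03} and \cite{Nik24}. Three further ingredients are needed here. First, \S\ref{sec:red} removes the multiplier and the $p$-part of the fundamental group. Second, Proposition \ref{prop:van} is a vanishing theorem valid for all root systems in all characteristics. Third, the $\rho_v$ need not be defined over a cyclotomic field, so $\cO$ is not generated by roots of unity. We handle this with the field of norms in \S\ref{sec:coef}, and with a second family of variables and a second shrinking in \S\ref{sec:charp}.

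We do not address the existence of local lifts, or smoothness at primes outside $T$. We obtain no useful bound on $T$ or on the ramification of $\cO'$.

\section{Notation}

We write $\Gamma_v\subset\Gamma_F$ for a decomposition group, $\Gamma_{F,T}$ for the Galois group of the maximal extension unramified outside $T$, and $\kappa$ for the $p$-adic cyclotomic character. The sets $T$ are finite and contain $S$. For a finite place $w\nmid p$ of norm $q_w$, let $\sigma_w$ be a Frobenius lift and $\tau_w$ a generator of the pro-$p$ tame inertia. When a prime is chosen by the Chebotarev theorem, its decomposition group is chosen with it. The Tate dual of $M$ is $M^*$. For a $p$-group $N$ we put $\Phi(N)=[N,N]N^p$.

For a smooth group $H$ with Lie algebra $\fh$ and a local ring $A$, put $\Hh(A)=\ker(H(A)\to H(A/\fm_A))$. Over a discrete valuation ring with uniformizer $\varpi$, let $H_n$ be the kernel of reduction modulo $\varpi^n$. For $l\le n$ we write the isomorphism $\fh/\varpi^l\simeq H_n/H_{n+l}$ as $X\mapsto\exp(\varpi^nX)$. For a root $\alpha$ we use the notation $u_\alpha$, $U_\alpha$, $X_\alpha$ and $H_\alpha=[X_\alpha,X_{-\alpha}]$ of a Chevalley system. Length is denoted by $\len$. The length of an element is the length of the submodule it generates, and the exponent of a module is the largest length of an element.

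Put $d_v=[F_v:\Q_p]$ for $v\mid p$, $d_v=-1$ for $v\mid\infty$, and $d_v=0$ otherwise. As $F$ is totally real, $\sum_v d_v=0$. For $v\mid p$, let $Z^1_g(\Gamma_v,V)$ be the space of cocycles that become coboundaries in $V\otimes B_{\mathrm{dR}}$. For other $v$, put $Z^1_g=Z^1$. The following facts concern deformations in characteristic $0$ and involve no condition on $p$.

\begin{prop}[{\cite[\S3.3]{BG19}; see also \cite[proof of Theorem 5.13]{Nik24}}]\label{prop:BG}
The ring $R_v[1/p]$ is equidimensional of dimension $\dim G^\der+d_v\dim\mathrm{Flag}_{G^\der}$, and its formally smooth locus is open and dense. Its tangent space at a point $x$ is $Z^1_g(\Gamma_v,x(\fg^\der)[1/p])$. If $v\nmid p$ and $x(\fg^\der)(1)[1/p]$ has no invariants, then $x$ is formally smooth.
\end{prop}

A rigid analytic neighbourhood of a point on a component is Zariski dense in that component (compare \cite[Lemma 4.9]{FKP21}). After enlarging $\cO_0$ and moving $\rho_v$ within its class modulo $p^\nu$, we may therefore assume that \emph{$\rho_v$ is a formally smooth point of the chosen component for each finite $v\in S$}.

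Let $\cE\to\cB$ be a surjection of profinite groups whose kernel $M$ is a finite abelian $p$-group. Let $\beta:\Gamma_{F,T}\to\cB$ be a homomorphism with lifts $\beta_v:\Gamma_v\to\cE$ for $v\in T$. A set-theoretic lift of $\beta$ gives a $2$-cocycle $a$, and the $\beta_v$ give cochains $b_v$ with $db_v=a|_{\Gamma_v}$. These define the \emph{obstruction class} $o\in H^2_c(\Gamma_{F,T},M)$ in compactly supported cohomology. We use Poitou--Tate duality in the following form, valid over any number field (see \cite[Chapter 5]{Nek06} and \cite[I.4, II.3]{Mil06}).

\begin{prop}\label{prop:PT}
The group $H^2_c(\Gamma_{F,T},M)$ is dual to $H^1(\Gamma_{F,T},M^*)$, functorially in $M$. Multiplying $\beta_v$ by a cocycle $z$ changes $o(\psi)$ by $\pm\mathrm{inv}_v(z\cup\psi)$. Enlarging $T$, with unramified lifts at the new places, does not change $o(\psi)$. Given subgroups $L_v\subseteq H^1(\Gamma_v,M)$, there is a lift of $\beta$ on $\Gamma_{F,T}$ differing from each $\beta_v$ by a class in $L_v$ if and only if $o$ vanishes on the dual Selmer group defined by the $L_v^\perp$.
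\end{prop}

\section{The lifting method}

\subsection{Reduction to a semisimple group}\label{sec:red}

Let $\pi:H\to G^\der$ be the central isogeny whose kernel $C$ is the $p$-primary part of the fundamental group of $G^\der$. It is bijective on $k$-points, and $\pi_1(H)$ has order prime to $p$. Fix a pinning of $H$, with maximal torus $\bT_0$. The $H_\alpha$ with $\alpha$ simple form a basis of $\ft_0=\mathrm{Lie}\,\bT_0$.

\begin{prop}\label{prop:red}
After enlarging $\cO_0$, and adding to $S$ at most one prime $w$ with a ramified, formally smooth lift $\rho_w$, there exist:
\begin{itemize}
\item a finite quotient $\Delta=\Gal(K/F)$ of $\Gamma_{F,S}$ with $\mu_{p^3}\subset K$, acting on $H$ by pinned automorphisms;
\item a normalized cocycle $\eta\in Z^2(\Delta,Z_H(\cO_0))$, defining an extension $G_1$ of $\Delta$ by $H$;
\item a continuous map $\widetilde\mu:\Gamma_{F,S}\to G(\cO_0)$;
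\end{itemize}
with the following properties. A homomorphism $\gamma\mapsto(h(\gamma),\gamma)$ into $G_1$ gives a homomorphism $\gamma\mapsto\pi(h(\gamma))\widetilde\mu(\gamma)$ into $G$, with multiplier $\mu$ and with the same adjoint representation in characteristic $0$. All the $\rho_v$ arise in this way, and $\rbar$ arises from a section $\Delta\to G_1(k)$.
\end{prop}

\begin{proof}
On $\overline{\Z}_p$-points, the stabilizer of the pinning in $G$ surjects onto $G/G^\der$, with kernel the centre of $G^\der$. Since $E_0$ has finitely many extensions of each degree, after enlarging $\cO_0$ we can lift $\mu$ to a continuous map $\widetilde\mu$ into this stabilizer, with $\widetilde\mu(1)=1$. Conjugation by $\widetilde\mu$ is an action of $\Gamma_{F,S}$ by pinned automorphisms. Put $\eta_0(\gamma,\gamma')=\widetilde\mu(\gamma)\widetilde\mu(\gamma')\widetilde\mu(\gamma\gamma')^{-1}$. The homomorphisms with multiplier $\mu$ are the maps $h\widetilde\mu$ with $h$ valued in $G^\der$ and
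\begin{equation}\label{eq:tw}
h(\gamma\gamma')=h(\gamma)\,\gamma(h(\gamma'))\,\eta_0(\gamma,\gamma').
\end{equation}
Write $\rho_v=h_v\widetilde\mu$. Enlarging $\cO_0$ again, lift $h_v$ to a continuous map $\widetilde h_v$ into $H(\cO_0)$. It satisfies \eqref{eq:tw} with a $Z_H$-valued cocycle $\eta_v$ lifting $\eta_0|_{\Gamma_v}$. The obstruction to lifting $\eta_0$ to a global cocycle $\eta$ lies in $H^3(\Gamma_{F,S},C)=\bigoplus_{v\mid\infty}H^3(\Gamma_v,C)$, so it vanishes. Choose $\eta$ and put $c_v=[\eta_v/\eta]\in H^2(\Gamma_v,C)$.

The family $(c_v)$ comes from a global class exactly when its image in the dual of $H^0(\Gamma_F,C^*)$ is zero. For every finite $w$, the group $H^2(\Gamma_w,C)$ surjects onto this dual. Suppose the image is nonzero. By Lemma \ref{lem:heis}, each $c\in C$ is a commutator $[a,b]$ of elements of $\Hh(\cO_0)$ of $p$-power order, once $\cO_0$ is large enough. Choose $w\notin S$ with $\sigma_w$ so close to $1$ in $\Gamma_{F,S}$ that it acts trivially on $H$, that $\rbar(\sigma_w)$ and the reduction of $\widetilde\mu(\sigma_w)$ are trivial, and that $q_w\equiv1$ modulo $|C|$ and the orders of all the $b$. Then
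\[
\rho_w(\sigma_w)=\pi(a)\widetilde\mu(\sigma_w),\qquad \rho_w(\tau_w)=\pi(b)
\]
defines a lift with multiplier $\mu$. Evaluating the tame relation shows that its class in $H^2(\Gamma_w,C)\simeq C$ is $c^{\pm1}$. So we can choose $c\neq1$ to cancel the image of $(c_v)_{v\in S}$. This $\rho_w$ is ramified, since $b$ is not central. It is formally smooth, since its adjoint representation has finite image. Add $w$ to $S$.

Now modify $\eta$ by a global $C$-valued cocycle, and the $\widetilde h_v$ by $C$-valued cochains, so that $\eta_v=\eta|_{\Gamma_v}$ for all $v\in S$. The representation $\rbar$ lifts uniquely, because $\pi$ is bijective on $k$-points. Take for $\Delta$ a large enough finite quotient.
\end{proof}

From now on $\rbar$ and the $\rho_v$ take values in $G_1$. By a \emph{pair} $(\bT,\alpha)$ we mean a split maximal torus of $H$ and one of its roots. Fix a finite set $\mathcal R$ of pairs over $\cO_0$ whose root spaces $\fh_\alpha$ span $\fh$. It exists because $\Ad(u_\alpha(1))X_{-\alpha}=X_{-\alpha}+H_\alpha-X_\alpha$. Put $Y=X_*(\bT_0/Z_H)$, and fix a finite set $\mathcal Y$ of regular cocharacters generating $Y$.

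\subsection{The coefficient ring}\label{sec:coef}

Put $E_j=E_0(\zeta_{p^j})$. After an unramified extension of $E_0$, all $E_j$ have residue field $k$. We use the following consequence of the theory of fields of norms \cite[\S\S2.3, 3.1]{Win83}. There is a finite \emph{separable} extension $\F_p((z))\subseteq k((t))$ such that, for every $n$ and infinitely many $j$, there is an isomorphism of $k$-algebras
\begin{equation}\label{eq:norms}
k[t]/t^n\simeq \cO_{E_j}/\fm_{E_j}^n,\qquad 1+z\mapsto\zeta_{p^j}.
\end{equation}
The theory gives ring isomorphisms for all large $j$. We keep infinitely many $j$ that induce the same identification of residue fields.

Let $\lambda\in Y$ act on $H_{k[[t]]}$ by conjugation by $\lambda(1+z)$, and put $P=\Hh(k[[t]])\rtimes Y$. Cocycles on $P$ are taken to be continuous on the first factor. Call a cocycle $\psi$ with values in the dual of $\fh$ \emph{neutral} if $\psi(\lambda)|_{\ft_0}=0$ for all $\lambda\in Y$. This depends only on the class of $\psi$, and it can be tested on $\mathcal Y$.

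\begin{prop}\label{prop:van}
Every neutral cocycle $\psi:P\to V=\fh^\vee\otimes k((t))$ is a coboundary.
\end{prop}

\begin{proof}
Write $V=V_0\oplus\bigoplus_\alpha V_\alpha$ for the weight decomposition, so that $V_0$ is dual to $\ft_0$. Identify $V_\alpha$ with $k((t))$ by evaluation at $X_{-\alpha}$. Then
\begin{equation}\label{eq:V0}
(u_\alpha(x)-1)v=-x\,v(H_\alpha)\in V_\alpha\qquad(v\in V_0).
\end{equation}
Take $\lambda_0\in\mathcal Y$. As $\lambda_0-1$ is invertible on $\bigoplus V_\alpha$, we may subtract a coboundary and assume $\psi(\lambda_0)=0$. Then $\psi$ maps the abelian group $D=\widehat{\bT}_0(k[[t]])\times Y$ into $V^{\lambda_0}=V_0$. By neutrality $\psi|_Y=0$.

Fix a root $\alpha$. Conjugation by the $\lambda\in Y$ orthogonal to $\alpha$ shows that $\psi(u_\alpha(x))\in V_{-\alpha}\oplus V_0\oplus V_\alpha$. Call its components $f_-(x)$, $f_0(x)$ and $f_+(x)$. Let $\theta\in D$ act on $U_\alpha$ by the scalar $a$. The relation $\theta u_\alpha(x)=u_\alpha(ax)\theta$ and \eqref{eq:V0} give
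\begin{equation}\label{eq:f}
f_-(ax)=a^{-1}f_-(x),\quad f_0(ax)=f_0(x),\quad f_+(ax)=af_+(x)+ax\,\psi(\theta)(H_\alpha).
\end{equation}
The scalars $a$ include all squares of elements of $1+tk[[t]]$. They also include $1+z$, which is attained with $\theta\in Y$.

The function $f_-$ is additive. The elements $a_1=1+t^2$, $a_2=1+t^4$ and $a_3=1+t^2+t^4$ are such squares in every characteristic. They satisfy $a_1+a_2=a_3+1$ but $a_1^{-1}+a_2^{-1}\ne a_3^{-1}+1$. Hence $f_-=0$. Now $f_0$ is additive, and $a=1+z$ shows that it vanishes on $I=zt\,k[[t]]$.

On $I$ the function $f_+$ is therefore additive. It is continuous and commutes with $1+z$, so it extends to an $\F_p((z))$-linear endomorphism of $k((t))$. By separability it has the form $\sum_\iota c_\iota\iota$, where $\iota$ runs over the $\F_p((z))$-embeddings of $k((t))$ into its algebraic closure. By independence of characters, \eqref{eq:f} gives $c_\iota(\iota(a)-a)=0$ for $\iota\ne\mathrm{id}$, and $\psi(\theta)(H_\alpha)=0$. An embedding that fixes all the squares above is the identity. We conclude that $\psi|_D=0$, and that $\psi(u_\alpha(x))=xv_\alpha$ for $x\in I$, with $v_\alpha\in V_\alpha$.

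By \eqref{eq:V0} we may subtract the coboundary of an element of $V_0$ and assume $v_\alpha=0$ for all simple $\alpha$. For such $\alpha$ and $x,y\in I$, apply $\psi$ to
\begin{equation}\label{eq:sl2}
u_\alpha(x)u_{-\alpha}(y)=u_{-\alpha}\Big(\frac{y}{1+xy}\Big)\alpha^\vee(1+xy)\,u_\alpha\Big(\frac{x}{1+xy}\Big).
\end{equation}
We find $u_\alpha(x)v_{-\alpha}\in V_{-\alpha}$. The component $V_{-\alpha}\to V_\alpha$ of $u_\alpha(x)$ is multiplication by $-x^2$, so $v_{-\alpha}=0$.

Let $P_I$ be the congruence subgroup of level $I$ in $\Hh(k[[t]])$. By the cocycle relation, $\psi|_{P_I}$ is the restriction of a regular function on the big cell. It vanishes on the group generated by the intersections of $P_I$ with $\bT_0$ and with the $U_{\pm\alpha}$ for simple $\alpha$. That group is Zariski dense in $H$, so $\psi|_{P_I}=0$. Finally, $P_I$ is normal in $P$, and $V^{P_I}=0$ by \eqref{eq:V0}. Thus $\psi=0$.
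\end{proof}

\begin{cor}\label{cor:m}
There is an integer $m\ge3$ such that $t^{m-3}\psi$ is a coboundary for every neutral cocycle $\psi:P\to\fh^\vee\otimes k[t]/t^m$.
\end{cor}

\begin{proof}
Suppose there is a counterexample $\psi_m$ for each $m$. A cocycle modulo $t^n$ vanishes on $H_{4n}\subseteq[H_n,H_n]$ (Lemma \ref{lem:comm}), so there are finitely many of them. Hence a subsequence of the $\psi_m$ converges to a neutral cocycle $\psi$ with values in $\fh^\vee\otimes k[[t]]$. By Proposition \ref{prop:van}, some $t^c\psi$ is an integral coboundary. For large $m$ in the subsequence we have $\psi_m\equiv\psi\pmod{t^3}$. Then $t^{m-3}\psi_m=t^{m-3}\psi \bmod t^m$ is a coboundary, a contradiction.
\end{proof}

Fix this $m$. Choose $j$ for which \eqref{eq:norms} holds with $n=5m$, and put $E=E_j$, $\cO=\cO_E$ and $\zeta=\zeta_{p^j}$. Let $\varpi$ be a uniformizer corresponding to $t$. We take $j$ so large that $\fm_{\cO_0}\subseteq\varpi^{5m}\cO$, that $p^j\geq 5m$, and that $\lambda(\zeta)$ is regular for all $\lambda\in\mathcal Y$. Let $n_H$ be the order of $Z_H$. Put $J=j+\mathrm{ord}_p(n_H)$ and $\Lambda=Y/p^JY$.

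Let $A$ be a complete local $\cO_0$-algebra with residue field $k$, equipped with $\zeta_1,\dots,\zeta_d\in1+\fm_A$ satisfying $\zeta_i^{p^J}=1$. Let $(\lambda_i)\in\Lambda^d$ act on $H_A$ through $\prod\lambda_i(\zeta_i)$. Define $\cG(A)$ to be the group of triples $(h,\lambda,\gamma)\in H(A)\times\Lambda^d\times\Delta$ such that $(h,\gamma)$ reduces to $\rbar(\gamma)$, with product
\[
(h,\lambda,\gamma)(h',\lambda',\gamma')=\big(h\cdot\lambda(\gamma(h'))\cdot\eta(\gamma,\gamma'),\ \lambda+\gamma\lambda',\ \gamma\gamma'\big).
\]
It is an extension of $\Delta$ by $\cN(A)=\Hh(A)\rtimes\Lambda^d$. We equip $\cO$ with the single element $\zeta$.

The factor $\Lambda$ can be removed at the end. Choose a $p^J$-th root of unity $\zeta'$ with $\zeta'^{\,n_H}=\zeta$, and let $\cO'$ be the ring of integers of $E(\zeta')$. Since $n_HY\subseteq X_*(\bT_0)$, we have a homomorphism
\begin{equation}\label{eq:back}
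\cG(\cO)\longrightarrow G_1(\cO'),\qquad (h,\lambda,\gamma)\longmapsto\big(h\cdot(n_H\lambda)(\zeta'),\ \gamma\big).
\end{equation}
It preserves the action on $\fh$ and carries $\cN(\cO)$ into $\Hh(\cO')$.

\subsection{Doubling method}

The first lemma is a variant of a theorem of Shafarevich \cite[Theorem 13]{SW98}. We give the proof because we need to prescribe Frobenius elements. For the two lemmas after it, compare \cite[\S5]{Luo26}.

Fix $\mu_p\simeq\F_p$. For a number field $L\supset\mu_p$, we regard elements $f\in L^\times/L^{\times p}$ as characters of $\Gamma_L$. At $\fv\nmid p$ we normalize $\tau_\fv$ so that $f(\tau_\fv)=\mathrm{ord}_\fv(f)$. Up to a universal sign, the local invariant of $f\cup f'$ is then $f(\sigma_\fv)f'(\tau_\fv)$ when $f$ is unramified at $\fv$.

\begin{lem}\label{lem:D}
Let $L\subseteq\Omega$ be finite Galois extensions of $F$, unramified outside $T$, with $\mu_{p^2}\subset L$ and with $N=\Gal(\Omega/L)$ a $p$-group. Let $\epsilon\in\Phi(N)$. Let $W\subseteq T\setminus S$ consist of primes split in $L$, and let $y_w\in\F_p$ satisfy $\prod_{w\in W}\tau_w^{y_w}=1$ in $N/\Phi(N)$. Let $X$ be an element of an $\F_p[\Gal(L/F)]$-module $M$. Then there are a nonempty finite set $U$ of primes outside $T$, split in $L$, and a class $h\in H^1(\Gamma_{F,T\cup U},M)$ such that:
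\begin{itemize}
\item $h$ is trivial at all places of $T\setminus W$;
\item $h(\tau_w)=0$ and $h(\sigma_w)=y_wX$ for $w\in W$;
\item for $u\in U$ we have $h(\tau_u)\in\F_p^\times X$, and a suitable $\sigma_u$ maps to $\epsilon$ and has $h(\sigma_u)=0$.
\end{itemize}
\end{lem}

\begin{proof}
Put $e=2$ if $p$ is odd and $e=3$ if $p=2$. We construct distinct primes $u_1,u_2,\dots$ outside $T$, places $\fu_n\mid u_n$ of $L$, and elements $f_n\in L^\times/L^{\times p}$. We require that $\sigma_{u_n}$ map to $\epsilon$, and that $f_n$ ramify only at $\fu_n$, with $f_n(\tau_{\fu_n})=1$. At the chosen place above $w\in W$ we require $f_n(\sigma_w)=y_w/e$. At all other places above $T$ we require $f_n$ to be trivial. We claim that the Frobenius values of $f_n$ above $u_1,\dots,u_{n-1}$ can be prescribed as well.

Let $a_\fv$ denote all the prescribed values. Let $L'$ be the maximal elementary abelian $p$-extension of $L$ unramified outside $T\cup\{u_1,\dots,u_{n-1}\}$. By Proposition \ref{prop:PT} over $L$, the element $f_n$ exists if $\sigma_{\fu_n}=\prod\tau_\fv^{a_\fv}$ in $\Gal(L'/L)$. Both this product and $\epsilon$ are trivial on $\Omega\cap L'$, which is the fixed field of $\Phi(N)$. So the Chebotarev theorem provides $u_n$, proving the claim.

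For $1\ne g\in\Gal(L/F)$ put $a_{in}(g)=f_i(\sigma_{g\fu_n})$ and $D_i=a_{ii}$. For a function $a$ put $a^*(g)=\kappa(g)a(g^{-1})$. The reciprocity law for $f_i\cup gf_n$ gives
\[
a_{in}=a_{ni}^*,\qquad\text{and in particular}\qquad D_i^*=D_i.
\]
We may choose $a_{ni}$ freely for $i<n$. We seek a set $I$ of $e$ indices with $\sum_{i\in I}a_{in}=0$ for all $n\in I$.

If $p$ is odd, choose $a_{ni}=-D_i$. There are $i<n$ with $D_i=D_n$, and $I=\{i,n\}$ works.

Let $p=2$. We first show that $D_i(g)=0$ when $g$ is an involution. Induce the quadratic character $f_i$ from $L$ to the fixed field $L^g$, and consider the second Stiefel--Whitney class of this real representation, in $\mathrm{Br}(L^g)[2]$. At a place that does not split in $L$, the representation is either unramified or the sum of the trivial character and another character, so the local class is zero. At a split place it is $f_i\cup gf_i$. Thus the only local invariant that can be nonzero is the one below $\fu_i$, which is $D_i(g)$. Reciprocity gives $D_i(g)=0$.

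We can therefore write $D_i=B_i+B_i^*$, with $B_i$ depending only on $D_i$. Choose $a_{ni}=B_i$ if no index strictly between $i$ and $n$ has the value $D_i$, and $a_{ni}=B_i^*$ otherwise. Let $I$ consist of three consecutive occurrences of one value $D$. For each $n\in I$ the required sum is $D+B+B^*=0$.

In both cases $f=\sum_{i\in I}f_i$ is ramified at $\fu_n$ and trivial at its other conjugates, for $n\in I$. Choose $\sigma_{u_n}$ in the kernel of $f$. By the double coset formula, the corestriction $h=\mathrm{cor}_{L/F}(fX)$ and the set $U=\{u_n:n\in I\}$ have the required properties.
\end{proof}

Now let $\cE\to\cB$ be a surjection of finite groups whose kernel $M$ is an elementary abelian $p$-group. Let $\beta:\Gamma_{F,T}\to\cB$ be surjective, with local lifts $\beta_v$ for $v\in T$ and obstruction class $o$. Let $L/F$ be a Galois subextension of the field cut out by $\beta$, containing $\mu_{p^2}$. Assume that the preimage $N\subseteq\cE$ of $\beta(\Gamma_L)$ is a $p$-group centralizing $M$. Fix a spanning set $\cX$ of $M$ and elements $\epsilon_X\in N$ for $X\in\cX$.

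We consider lifts $\beta':\Gamma_{F,T\cup W}\to\cE$ that are $M$-conjugate to $\beta_v$ at each $v\in T$, where each $w\in W$ splits in $L$ and
\begin{equation}\label{eq:type}
\beta'(\tau_w)\in\F_pX_w,\qquad\beta'(\sigma_w)=y_w\,\epsilon_{X_w}\qquad(X_w\in\cX,\ y_w\in M).
\end{equation}

\begin{lem}\label{lem:stepA}
If $o$ vanishes on $H^1(\cB,M^*)$, then such a lift exists.
\end{lem}

\begin{proof}
Consider the linear forms $\psi\mapsto\langle X,\psi(\gamma)\rangle$ on $H^1(\Gamma_{F,T},M^*)$, where $X\in\cX$ and $\beta(\gamma)$ is the image of $\epsilon_X$. A class killed by all of them vanishes on $\ker\beta$, so it lies in $H^1(\cB,M^*)$. Hence $o$ is a linear combination of these forms. Realize the elements $\gamma$ that occur as Frobenius elements of distinct primes $w$. At $w$ take the local lift $\sigma_w\mapsto\epsilon_X$, $\tau_w\mapsto n_wX$. For suitable $n_w\in\F_p$, the new obstruction class vanishes on $H^1(\Gamma_{F,T},M^*)$. This is the dual Selmer group for the zero conditions on $T$ and the unramified conditions at the new primes. Apply Proposition \ref{prop:PT}.
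\end{proof}

\begin{lem}\label{lem:stepB}
Let $\beta'$ be such a lift. Suppose that either
\begin{enumerate}[(a)]
\item all $\epsilon_X$ equal $1$, and $\sum_{w\in W}\beta'(\tau_w)\otimes y_w=0$ in $M\otimes_{\F_p}M$; or
\item $\Phi(N)$ contains $M$ and all $\epsilon_X$.
\end{enumerate}
Then there is such a lift, for a larger set $W$, in which all $y_w$ are zero and the $\beta'(\tau_w)$ span $M$.
\end{lem}

\begin{proof}
Choose a basis of $M$ in $\cX$ and write $-y_w=\sum_Xy_{w,X}X$. For each basis element $X$ in turn, apply Lemma \ref{lem:D} to the field cut out by the current lift and the current set of places, with $\epsilon_X$ and the $y_{w,X}$. Multiply the lift by a cocycle representing $h$. The elements $\beta'(\tau_w)$ at the original primes never change. In case (a), the hypothesis of Lemma \ref{lem:D} holds because $\sum_wy_{w,X}\beta'(\tau_w)=0$. In case (b), every lift maps $\Gamma_L$ onto $N$ by the Frattini argument, and $\beta'(\tau_w)\in\Phi(N)$.
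\end{proof}

\subsection{Deformations in characteristic $p$}\label{sec:charp}

For $1\le n\le5m$ put
\[
A_{d,n}=k[x_1,\dots,x_d,x'_1,\dots,x'_d]/\fm^n,\qquad\zeta_i=1+x_i,
\]
where $\fm$ is generated by all the variables.

\begin{defn}\label{def:adm}
A homomorphism $r:\Gamma_{F,T}\to\cG(A_{d,n})$ over $\Delta$ is \emph{admissible} if the following hold.
\begin{enumerate}
\item For $v\in S$, the restriction $r|_{\Gamma_v}$ is $\cN(A_{d,n})$-conjugate to the constant lift $\rbar|_{\Gamma_v}$.
\item Each $w\in T\setminus S$ splits in $K$ and is of one of two kinds. At a \emph{diagonal prime}, $r(\Gamma_w)\subseteq\Lambda^d$, and $r(\tau_w)$ is an element of $\mathcal Y$ placed in one of the $d$ factors. At a \emph{root prime}, $r(\sigma_w)=1$ and $r(\tau_w)\in u_\alpha(\fm)$ for some $(\bT,\alpha)\in\mathcal R$.
\item Every element of $\mathcal Y$ occurs in every factor, and the inertia groups above the root primes generate $\Hh(A_{d,n})$.
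\end{enumerate}
\end{defn}

In particular an admissible homomorphism is surjective. The next proof uses Shafarevich's shrinking procedure \cite{SW98}; compare \cite[\S6]{Luo26}.

\begin{prop}\label{prop:charp}
Admissible homomorphisms exist for all $d\geq1$ and $1\le n\le5m$.
\end{prop}

\begin{proof}
We use induction on $n$, for all $d$ at once. For $n=1$ the target is $\Lambda^d\rtimes\Delta$. Let $w$ be a prime split in $K(\mu_{p^J})$ at which all classes of $H^1(\Gamma_{F,S},\Lambda^*)$ are trivial. By Proposition \ref{prop:PT}, there is a class in $H^1(\Gamma_{F,S\cup\{w\}},\Lambda)$ that is trivial on $S$ and takes any prescribed value on $\tau_w$. Summing such classes, with one prime for each element of $\mathcal Y$ and each factor, gives $r$.

For the inductive step we need specialization maps. Divide the variables of $A_{sd,n}$, and the factors of $\Lambda^{sd}$, into $s$ blocks. For $\bc\in\{0,1\}^s$, send the $i$-th block of variables to $c_i$ times the variables of $A_{d,n}$, and send the $i$-th block $\Lambda^d$ to $\Lambda^d$ by multiplication by $c_i$. Since $1+c_ix=(1+x)^{c_i}$, this defines a homomorphism
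\[
\pi_\bc:\cG(A_{sd,n})\longrightarrow\cG(A_{d,n}).
\]
For $\bc\ne0$ it preserves admissibility, once we discard the diagonal primes that become unramified.

For fixed $g$, any $\F_p$-valued function of $\pi_\bc(g)$ is a polynomial in $\bc$ of degree bounded independently of $s$ and $g$. Indeed, $\pi_\bc(g)$ is determined by boundedly many $\F_p$-valued coordinates, each a polynomial of bounded degree. This is clear for the component in $H$. For the component in $\Lambda^d$, use the identity $(1+x)^{\sum c_ia_i}=\prod(1+c_ix)^{a_i}$ in $\F_p[x]/x^{p^J}$. We also use the Chevalley--Warning theorem, with $c_i=b_i^{p-1}$: boundedly many polynomials of bounded degree that vanish at $0$ have a common zero $\bc\ne0$ in $\{0,1\}^s$ once $s$ is large.

Fix $d$. Take $d_1=s_1d$ with $s_1$ large, and then $d_2=s_2d_1$ with $s_2$ large. Write $M_d=\fh\otimes\fm^n/\fm^{n+1}$ for the kernel of $\cG(A_{d,n+1})\to\cG(A_{d,n})$. Let $r$ be admissible for $(d_2,n)$. Its local restrictions have lifts to $\cG(A_{d_2,n+1})$ of the shapes in Definition \ref{def:adm}. Let $o$ be the obstruction class.

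For a cocycle $\psi:\cG(A_{d_1,n})\to M_{d_1}^*$, the obstruction class of $\pi_\bc r$ takes the value $o(\psi_\bc)$ on $\psi$, where
\[
\psi_\bc(g)(X)=\psi(\pi_\bc g)(\pi_\bc X).
\]
Extend $o$ linearly to all functions $\cG(A_{d_2,n})\to M_{d_2}^*$. We see that $o(\psi_\bc)$ is a polynomial in $\bc$ of bounded degree, vanishing at $0$. The number of cocycles $\psi$ does not depend on $s_2$. So for some $\bc\ne0$ the hypothesis of Lemma \ref{lem:stepA} holds for $\pi_\bc r$. Apply that lemma with $L=K$, with $\cX$ the union of the groups $u_\alpha(\fm^n)$ for pairs in $\mathcal R$, and with all $\epsilon_X=1$. We obtain a lift $r'$ to $\cG(A_{d_1,n+1})$ satisfying \eqref{eq:type}.

Now specialize from $d_1$ to $d$. The image of $\sum_wr'(\tau_w)\otimes y_w$ in $M_d\otimes_{\F_p}M_d$ is a homogeneous polynomial of degree $2n$ in $\bc$. So it vanishes for some $\bc\neq0$. Lemma \ref{lem:stepB}(a), applied to $\pi_\bc r'$, gives an admissible homomorphism for $(d,n+1)$.
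\end{proof}

Take $d=1$ and $n=5m$, and specialize by $x_1\mapsto\zeta-1$, $x_1'\mapsto\varpi$. This gives a homomorphism $r:\Gamma_F\to\cG(\cO/\varpi^{5m})$, which we fix. Let $\Pi$ be the image of $\Gamma_F$ in $(\Lambda\rtimes\Delta)\times\Z_p^\times$ under $r$ and $\kappa$. Let $\cG$ be the preimage of $\Pi$ in $\cG(\cO)\times\Z_p^\times$, so that
\[
1\longrightarrow\Hh(\cO)\longrightarrow\cG\longrightarrow\Pi\longrightarrow1.
\]
By Definition \ref{def:adm}(3), the group $\cG$ contains $\cN(\cO)\times1$, and $(r,\kappa)$ maps $\Gamma_F$ onto $\cG/H_{5m}$. Choose $b\ge3$ with $1\times(1+p^b\Z_p)\subseteq\Pi$, and define open normal subgroups
\[
\cG_n=H_n\times(1+p^{n+b}\Z_p).
\]
By Lemma \ref{lem:comm},
\begin{equation}\label{eq:frat}
\cG_{4l}\subseteq[\cG_l,\cG_l]\,\cG_l^{p^l}\qquad(l\ge1).
\end{equation}

\subsection{Lifts of arbitrary precision}

A \emph{local lift} at $v$ now means a homomorphism $x:\Gamma_v\to\cG$ over the fixed map to $\Pi$. We omit the cyclotomic coordinate when describing one. Evaluation on topological generators embeds the local lifts in a power of $H(\cO)$. We use the following sets $\cM_v$ of local lifts. Each is a compact $E$-analytic submanifold, stable under conjugation by $\Hh(\cO)$.

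\smallskip
\emph{Places in $S$.} The restriction $r|_{\Gamma_v}$ is conjugate to the reduction of $\rho_v$ by an element of $\Hh(\cO)\lambda_v$, for some $\lambda_v\in\Lambda$. For infinite $v$ put $\mathcal U_v=\{\rho_v\}$. For finite $v$, let $\mathcal U_v$ be a small compact open neighbourhood of $\rho_v$ among the $\cO$-points of $R_v$. We choose it to consist of formally smooth points of the chosen component, congruent to $\rho_v$ modulo $p^\nu$, and ramified if $\rho_v$ is. Since $\pi$ is a local isomorphism on $E$-points, we may regard these points as homomorphisms into $G_1(\cO)$. Let $\cM_v$ be the set of $\Hh(\cO)\lambda_v$-conjugates of elements of $\mathcal U_v$.

\smallskip
\emph{Diagonal primes.} Let $r(\tau_w)=\lambda\in\mathcal Y$ and $r(\sigma_w)=\lambda'\in\Lambda$. Let $\cM_w$ consist of the $\Hh(\cO)$-conjugates of the lifts $\tau_w\mapsto\lambda$, $\sigma_w\mapsto\theta\lambda'$, with $\theta\in\widehat\bT_0(\cO)$. As $\lambda(\zeta)$ is regular, this is a manifold of dimension $\dim H$.

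\smallskip
\emph{Root primes.} For a pair $(\bT,\alpha)$, call $\theta\in\widehat\bT(\cO)$ \emph{generic} if no root takes the value $1$ on $\theta$, and no root other than $\alpha$ takes the value $\alpha(\theta)$. If $\alpha(\theta)\ne\pm1$, we can make $\theta$ generic by multiplying it by an element of $\ker\alpha$ arbitrarily close to $1$. Let $B$ be a compact open set of generic elements. Let $\cM(B)$ be the set of $\Hh(\cO)$-conjugates of the points $(\theta,u_\alpha(y))$, with $\theta\in B$ and $y\in\varpi\cO$. Since $\theta$ is regular, $\cM(B)$ is a compact submanifold of $H(\cO)^2$ of dimension $\dim H+1$, and $\alpha(\theta)$ is a submersion on it. Suppose $\Gamma_w$ has trivial image in $\Lambda\rtimes\Delta$. Then the fibre $\alpha(\theta)=q_w$ is a set $\cM_w$ of local lifts, given by the images of $\sigma_w$ and $\tau_w$. From now on a root prime is any prime equipped with such a set.

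\smallskip
For $x\in\cM_v$, let $Z_x\subseteq Z^1(\Gamma_v,x(\fh))$ be the lattice of integral tangent vectors to $\cM_v$. It is saturated and contains the coboundaries. Lemma \ref{lem:depth} gives, for each $l$, an integer $n_0\ge l$ with the following properties for all $x\in\cM_v$ and $n\ge n_0$:
\begin{itemize}
\item the $x'\in\cM_v$ with $x'\equiv x\pmod{\varpi^n}$ reduce modulo $\varpi^{n+l}$ to exactly the lifts $\exp(\varpi^n\xi)x$ with $\xi\in Z_x$;
\item for these $x'$ we have $Z_{x'}/\varpi^l=Z_x/\varpi^l$.
\end{itemize}
We call $n_0$ an \emph{$l$-depth} for $\cM_v$. The fibres of one $\cM(B)$ have a common $l$-depth.

\begin{defn}
Let $5m\le n\le\infty$. A \emph{datum of precision $n$} consists of:
\begin{itemize}
\item a set $T$, made up of $S$, the diagonal primes and finitely many root primes;
\item a surjection $\rho_n:\Gamma_{F,T}\to\cG/H_n$ over $\Pi$, where $H_\infty=1$;
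\item points $x_v\in\cM_v$ reducing to $\rho_n|_{\Gamma_v}$, for $v\in T$.
\end{itemize}
\end{defn}

By Lemma \ref{lem:comm}, surjectivity can be checked modulo $H_4$. The homomorphism $r$ gives a datum of precision $5m$. Indeed, at a root prime we have $q_w\equiv1\pmod{p^3}$, so we can send $\sigma_w$ to a generic element close to $\alpha^\vee(\sqrt{q_w})$.

The next observation is \cite[Lemma 2.2]{Luo26} in our setting; compare \cite[Claim 6.14]{FKP21}.

\begin{lem}\label{lem:div}
Given a datum of finite precision $n$, let $0\le c<l\le n-c$. The obstruction class for lifting $\rho_n\bmod H_{n-c}$ to $\cG/H_{n-c+l}$, with local lifts $x_v$, is divisible by $\varpi^c$ in $H^2_c(\Gamma_{F,T},\fh/\varpi^l)$.
\end{lem}

\begin{proof}
Lift $\rho_n$ set-theoretically to $\cG/H_{n+l}$. Its failure to be multiplicative, and its differences from the $x_v$, have the form $\exp(\varpi^na)$ and $\exp(\varpi^nb_v)$. Here $(a,(b_v))$ is a compactly supported cocycle with values in $\fh/\varpi^l$. Reducing the same lift modulo $H_{n-c+l}$ shows that the class in question is represented by $\varpi^c(a,(b_v))$.
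\end{proof}

A \emph{model of level $l$} for $(\bT,\alpha)$ is an element $(\theta,q)\in\cG_{4l}$ with $\theta\in\widehat\bT(\cO)$ generic and $\alpha(\theta)=q$, together with a compact open set $B\ni\theta$ of generic elements. Models exist: perturb $\alpha^\vee(\sqrt q)$, for some $q\ne1$ close to $1$. If $q_w\equiv q\pmod{p^{n+b}}$, put
\begin{equation}\label{eq:thetaw}
\theta_w=\theta\,\alpha^\vee\big(\sqrt{q_w/q}\big).
\end{equation}
Then $\alpha(\theta_w)=q_w$ and $\theta_w\equiv\theta\pmod{\varpi^n}$. For $n$ large, independently of $w$, we have $\theta_w\in B$.

\begin{thm}\label{thm:approx}
Let $l\ge m$. There are data of every finite precision $n\ge5m$, and all their sets $\cM_v$ have a common $l$-depth independent of $n$.
\end{thm}

\begin{proof}
Fix models of level $l$ for the pairs in $\mathcal R$. Given a datum of precision $n$, we construct one of precision $n+1$. Put
\[
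\cE=\cG/\cG_{n+1},\qquad M=H_{n+1-m}/H_{n+1}\simeq\fh/\varpi^m,\qquad\cB=\cE/M.
\]
Note that $p$ kills $M$. The map $\rho_n$ induces a surjection $\beta$ onto $\cB$. By Lemma \ref{lem:div}, its obstruction class $o$ is divisible by $\varpi^{m-1}$.

Let $\psi\in H^1(\cB,M^*)$, and regard it as a cocycle on $\cG$. It vanishes on $H_{4m}$ by \eqref{eq:frat}. So, by \eqref{eq:norms}, its restriction to $\cN(\cO)$ gives a cocycle on $P$ with values in $\fh^\vee\otimes k[t]/t^m$. Suppose this cocycle is neutral. By Corollary \ref{cor:m}, the class $\varpi^{m-3}\psi$ is trivial on $H_1$, so it comes from $H^1(\Pi,(M^*)^{H_1})$. The formulas
\[
(\alpha^\vee(1+t)-1)X_\alpha=(2t+t^2)X_\alpha,\qquad(u_\alpha(t)-1)X_{-\alpha}=tH_\alpha-t^2X_\alpha
\]
show that $\varpi^2$ kills the $H_1$-coinvariants of $M$, and hence $(M^*)^{H_1}$. Thus $\varpi^{m-1}\psi=0$, and $o(\psi)=0$.

At a diagonal prime $w$, with inertia $\lambda$, we may multiply the parameter $\theta$ of $x_w$ by any element of $\bT_0(\cO)\cap H_{n+1-m}$. The result is still in $\cM_w$ and still lifts $\beta|_{\Gamma_w}$. Up to conjugation, this changes the local lift by an arbitrary unramified class with values in $\ft_0/\varpi^m$. By local duality, $\psi$ is orthogonal to all such classes exactly when $\psi(\lambda)|_{\ft_0}=0$. So the classes orthogonal to all these changes, at all diagonal primes, are the neutral ones. Since $o$ kills those, we can make the changes so that $o$ vanishes on all of $H^1(\cB,M^*)$.

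Let $L$ be the fixed field of $\cG_m$, so that $N=\cG_m/\cG_{n+1}$. Let $\cX$ be the union of the root spaces of $M$ for the pairs in $\mathcal R$, and let $\epsilon_X$ be the image of the corresponding model. By \eqref{eq:frat}, the group $\Phi(N)$ contains $M$ and all $\epsilon_X$. Lemmas \ref{lem:stepA} and \ref{lem:stepB}(b) give a lift to $\cE$, and hence a lift $\rho_{n+1}$ to $\cG/H_{n+1}$ over $\Pi$.

At an old place, $\rho_{n+1}$ is the reduction of a conjugate of $x_v$. At a new prime $w$, it is the reduction of a lift $\sigma_w\mapsto\theta_w$, $\tau_w\mapsto u_\alpha(y)$, with $\theta_w$ as in \eqref{eq:thetaw}. For large $n$ this lift lies in $\cM(B)$ for one of our finitely many models. At the finitely many earlier steps, perturb $\theta_w$ to make it generic and choose any suitable $B$. Thus only finitely many manifolds and families occur, and they have a common $l$-depth.
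\end{proof}

\subsection{Relative deformation theory}

Write $\fh=\bigoplus\fa$, where each $\fa$ is the sum of the Lie algebras of one $\Delta$-orbit of simple factors. Let $n_\fa$ be the number of positive roots of $\fa$. Every $Z_x$ is the direct sum of its $\fa$-components, and
\begin{equation}\label{eq:rank}
\operatorname{rank}Z_{x,\fa}=\operatorname{rank}\fa+d_vn_\fa\qquad(x\in\cM_v).
\end{equation}
At auxiliary primes this is clear from the definitions. For $v\in S$ we have $Z_x\otimes E=Z^1_g(\Gamma_v,\fh_E)$, and the sum of \eqref{eq:rank} over $\fa$ holds by Proposition \ref{prop:BG} and oddness. So one inequality for each $\fa$ suffices. For finite $v$, the inequality $\ge$ follows from the local Euler characteristic formula if $v\nmid p$, and from regularity and \cite[Corollary 3.8.4]{BK90} if $v\mid p$. For infinite $v$, the inequality $\le$ is the classical fact that an involution of $\fa_E$ fixes a subspace of dimension at least $n_\fa$.

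Fix a datum of precision $n$, an ideal $\fa$ and an integer $l\le n$. Put $M_l=\fa/\varpi^l$. Let $\Sel_l\subseteq H^1(\Gamma_{F,T},M_l)$ be the Selmer group defined by the images of the $Z_{x_v,\fa}/\varpi^l$, and let $\Sel_l^*$ be the dual Selmer group.

\begin{lem}\label{lem:c}
There is a constant $c$, depending only on $\cG$, with the following properties.
\begin{enumerate}[(a)]
\item The exponents of $\Sel_l$ and $\Sel_l^*$ differ by at most $c$.
\item Let $\Omega$ be the fixed field of $\cG_{n'}$, where $l\le n'\le n$ and $n'<\infty$. For $i=1,2,3$, let $\phi_i$ be a class in $H^1(\Gamma_F,M_l)$ or $H^1(\Gamma_F,M_l^*)$, and let $\mathrm{pr}_i$ be a surjective linear map from its coefficient module to $\cO/\varpi^l$. Then some $\gamma\in\Gamma_\Omega$ satisfies $\len(\mathrm{pr}_i\,\phi_i(\gamma))\ge\len(\phi_i)-c$ for all $i$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lazard's theorem \cite[V.2.4]{Laz65} and Whitehead's lemmas, $H^i(H_1,\fa)$ and $H^i(H_1,\fa^\vee)$ are finite for $i\le2$ (compare \cite[Appendix B]{FKP21}). So the invariants of $M_l$ and $M_l^*$ have length at most some $c_1$. By inflation-restriction, $H^1(\cG,M_l)$ and $H^1(\cG,M_l^*)$ have exponent at most some $c_2$. Both constants are independent of $l$.

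(a) By the Greenberg--Wiles formula, \eqref{eq:rank} and $\sum d_v=0$, the lengths of $\Sel_i$ and $\Sel_i^*$ differ by at most $c_1$ for $i\le l$. The lattices $Z_x$ are saturated, so the local conditions for $M_i$ are the preimages of those for $M_l$ under $M_i\hookrightarrow M_l$. They are also the images under $M_l\to M_i$, so the dual conditions are preimages under $M_i^*\hookrightarrow M_l^*$. It follows that $\Sel_i\to\Sel_l[\varpi^i]$ and $\Sel_i^*\to\Sel_l^*[\varpi^i]$ have kernel and cokernel of length at most $c_1$. Hence the lengths of $\varpi^i\Sel_l$ and $\varpi^i\Sel_l^*$ differ by at most $4c_1$ for every $i$. This proves (a).

(b) The $\Q_p$-algebra generated by $H_1$ in $\End(\fa_E)$ contains $\log\Ad(u_\alpha(y))=y\,\mathrm{ad}X_\alpha$ for all $y\in\varpi\cO$. By Burnside's theorem it is the product of the $E$-endomorphism algebras of the simple factors. So, for some $c_3$, the $\Z_p$-algebra generated by $H_1$ contains $\varpi^{c_3}$ times the product of their integral endomorphism rings. Moreover $\cG$ permutes these factors transitively. Thus a $\cG$-stable subgroup of $M_l$ containing an element of length $e$ contains $\varpi^{l-e+c_3}M_l$. The same holds for $M_l^*$.

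The group $\phi_i(\Gamma_\Omega)$ is $\cG$-stable and contains an element of length at least $\len(\phi_i)-c_2$. So $\mathrm{pr}_i\,\phi_i(\Gamma_\Omega)$ contains all elements of length at most $e_i=\len(\phi_i)-c_2-c_3$. If $e_i\ge2$, the $\gamma$ whose image has length at most $e_i-2$ form a subgroup of index at least $4$. Three such subgroups do not cover $\Gamma_\Omega$. So any $c\ge c_2+c_3+1$ works.
\end{proof}

We next describe how to add a prime. Fix a model $(\theta,q)$ of level $l$ for a pair with $\fh_\alpha\subseteq\fa$. Suppose $n\ge4l$ is finite and large enough that $\theta_w\in B$ in \eqref{eq:thetaw}. Call $w\notin T$ a \emph{model prime} if $\rho_n(\sigma_w)\equiv(\theta,q)$ modulo $\cG_n$. We adjoin it to the datum as a root prime, with the unramified lift $x_w(\sigma_w)=\theta_w$.

Let $\alpha':\fh\to\cO$ be the surjective linear form that vanishes on the root spaces of $\bT$ and is proportional to $d\alpha$ on $\mathrm{Lie}\,\bT$. Since $\theta_w$ is regular,
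\begin{equation}\label{eq:Zw}
Z_{x_w}=\{\xi:\ \alpha'(\xi(\sigma_w))=0,\ \xi(\tau_w)\in\fh_\alpha\}.
\end{equation}
For the ideals other than $\fa$ this is the unramified condition, so their Selmer groups do not change. The group $\Gamma_w$ acts trivially on $M_l$ and $M_l^*$. For classes unramified at $w$, put
\[
\ev_w(\phi)=\alpha'(\phi(\sigma_w)),\qquad\ev_w^*(\psi)=\psi(\sigma_w)|_{\fh_\alpha}.
\]
Let $\Sel_l(w)$ be the new Selmer group. Let $\Sel_l^+(w)$ be the group obtained by requiring at $w$ only that $\xi(\tau_w)\in\fh_\alpha/\varpi^l$. Its dual Selmer group is the kernel of $\ev_w^*$ on $\Sel_l^*$, so the Greenberg--Wiles formula gives
\begin{equation}\label{eq:plus}
\len\big(\Sel_l^+(w)/\Sel_l\big)=l-\len\ev_w^*(\Sel_l^*).
\end{equation}
Also $\Sel_l(w)\subseteq\Sel_l^+(w)$, and $\Sel_l(w)\cap\Sel_l$ is the kernel of $\ev_w$ on $\Sel_l$. Hence
\begin{equation}\label{eq:drop}
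\len\Sel_l(w)\le\len\Sel_l-\len\ev_w(\Sel_l)+l-\len\ev_w^*(\Sel_l^*).
\end{equation}

Every cocycle on $\Gamma_F$ with values in $M_l$ or $M_l^*$ is a homomorphism on the preimage of $\cG_l$. So \eqref{eq:frat} has the following consequence.
\begin{equation}\label{eq:silent}
\parbox{0.8\textwidth}{Each element of $\cG_{4l}/H_n$ is the image of an element of $\Gamma_F$ on which all cocycles with values in $M_l$ or $M_l^*$ vanish.}
\end{equation}
Multiply such an element by the $\gamma$ of Lemma \ref{lem:c}(b) and apply the Chebotarev theorem. For any three classes, we obtain a model prime at which $\ev_w$ or $\ev_w^*$ lowers the length of each by at most $c$. We say that this prime \emph{detects} the classes.

\begin{prop}\label{prop:kill}
Let $l>4c$, and fix a model of level $l$ for each $\fa$. To any datum of sufficiently large finite precision we can adjoin finitely many model primes so that $\varpi^{l-1}$ kills $\Sel_l$ and $\Sel_l^*$ for every $\fa$.
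\end{prop}

\begin{proof}
Suppose one of the two groups has exponent $l$. By Lemma \ref{lem:c}(a), both contain classes of length at least $l-c$. Adjoin a model prime detecting them. By \eqref{eq:drop}, the length of $\Sel_l$ falls by at least $l-4c>0$. So the process stops.
\end{proof}

\subsection{Lifting to characteristic $0$}

\begin{prop}\label{prop:newton}
Consider a datum of finite precision $n$, with common $l$-depth $n_0$. Suppose that $\varpi^{e}$ kills $\Sel_l^*$ for every $\fa$, where $e<l$ and $n-e\ge n_0$. Then there is a datum $\rho$ of infinite precision, with the same $T$, the same sets $\cM_v$ and the same groups $\Sel_l$, such that $\rho\equiv\rho_n\pmod{\varpi^{n-e}}$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:div} and Proposition \ref{prop:PT}, the map $\rho_n\bmod H_{n-e}$ has a lift to $\cG/H_{n-e+l}$ whose local restrictions are $\exp(\varpi^{n-e}\xi_v)x_v$, with $\xi_v\in Z_{x_v}$. By the definition of depth, these are reductions of points of $\cM_v$ with the same tangent lattices modulo $\varpi^l$. So we have a datum of precision $n+1$ with the same Selmer groups. Iterate. The lifts converge, and their local restrictions converge in the compact sets $\cM_v$.
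\end{proof}

For a datum of infinite precision, let $\delta_\fa$ be the dimension of the Selmer group of $\fa_E$ defined by the spaces $Z_{x_v,\fa}\otimes E$. The module $\Sel_\infty=\varinjlim\Sel_l$ is cofinitely generated of corank $\delta_\fa$. As in Lemma \ref{lem:c}(a), the map $\Sel_l\to\Sel_\infty[\varpi^l]$ is surjective with kernel of bounded length. So $\len\Sel_l-\delta_\fa l$ is bounded, and if $\delta_\fa>0$ then $\Sel_l$ has exponent $l$ for all $l$. Call the datum \emph{rigid} if all $\delta_\fa$ are zero.

\begin{thm}\label{thm:rigid}
A rigid datum exists.
\end{thm}

\begin{proof}
Fix $l>\max(4c,m)$ and models of level $l$. The data of Theorem \ref{thm:approx}, together with any model primes, have a common $l$-depth $n_0$. Take one of large precision $n\ge n_0+l$. Apply Proposition \ref{prop:kill}, and then Proposition \ref{prop:newton} with $e=l-1$. In the resulting datum every $\Sel_l$ has exponent less than $l$, so it is rigid.
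\end{proof}

\section{Producing a locally smooth lift}

\subsection{Smoothness at the auxiliary primes}

\begin{lem}\label{lem:smooth}
Let $w$ be a diagonal prime or a root prime, and let $x\in\cM_w$ be ramified. Then $H^0(\Gamma_w,x(\fh_E)(1))=0$.
\end{lem}

\begin{proof}
We may assume that $x$ has the standard form. At a diagonal prime the inertia invariants are $\ft_0\otimes E$, and Frobenius acts on their twist by $q_w\ne1$. At a root prime, genericity shows that the Frobenius invariants of $\fh_E(1)$ form the line spanned by $X_{-\alpha}$. This vector is moved by $u_\alpha(y)$ when $y\ne0$.
\end{proof}

\subsection{Forcing ramification at the root primes}

Following \cite{KR03} and \cite[\S4.2]{Nik24}, we exchange an unramified prime for two new ones. In place of linear disjointness we use a central element of $\cG$.

\begin{thm}\label{thm:force}
There is a rigid datum that is ramified at all of its root primes.
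\end{thm}

\begin{proof}
Choose a rigid datum $\rho$ with the fewest unramified root primes, and suppose $w_0$ is one. Let $\fa$ contain its root space. Remove $w_0$ from the datum and call the remaining set $T$. By minimality the result is not rigid. By \eqref{eq:Zw}, the prime $w_0$ imposed one linear condition on unramified classes, and only on $\fa$. So now $\delta_\fa=1$, and the other ideals still have $\delta=0$.

We will take $l$ large, and write $O(1)$ for quantities bounded independently of $l$ and of the choices depending on it. We have $\len\Sel_l=l+O(1)$. There is a class $\phi\in\Sel_l$ of length $l$, and by Lemma \ref{lem:c}(a) a class $\psi\in\Sel_l^*$ of length $l-O(1)$. For the other ideals, the Selmer groups have length $O(1)$.

Fix a model $(\theta,q)$ of level $l$, for a pair $(\bT,\alpha)$ with $\fh_\alpha\subseteq\fa$. Choose $n\geq\max(4l,5m)$ large enough for model primes to be defined. We also require that $n-l$ be an $l$-depth for $\cM(B)$ and for all $\cM_v$ with $v\in T$, and that $\rho\bmod H_{n-l}$ be ramified at every root prime where $\rho$ is. Let $\Omega$ be the fixed field of $\cG_{n+l}$. We adjoin two model primes to the datum $\rho\bmod H_n$.

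\smallskip
\emph{The first prime.} Choose $\theta_1\in\bT(\cO)$ with $\theta_1\equiv\exp(\varpi^nX_1)\pmod{\varpi^{n+l}}$, where $X_1\in\fa$ and $\alpha'(X_1)=1$. By \eqref{eq:silent}, applied to $\rho$, there is $\gamma\in\Gamma_F$ with $\rho(\gamma)=(\theta_1\theta,q)$ on which all cocycles vanish. By Lemma \ref{lem:c}(b), there is $\gamma_0\in\Gamma_\Omega$ such that $\psi(\gamma_0)|_{\fh_\alpha}$ has length $l-O(1)$. Choose $\gamma_1$ with $\rho(\gamma_1)=(1,1+p^b)$. It acts trivially on $M_l$, and by $1+p^b$ on $M_l^*$. So on $\gamma_2=[\gamma_1,\gamma_0]\in\Gamma_\Omega$ every $M_l$-valued cocycle vanishes, while $\psi(\gamma_2)=p^b\psi(\gamma_0)$.

Choose $w_1$ with Frobenius close enough to $\gamma_2\gamma$. Then:
\begin{itemize}
\item $\rho(\sigma_{w_1})\equiv(\theta_1\theta,q)$ modulo $\cG_{n+l}$;
\item every class in $\Sel_l$ restricts to zero at $w_1$;
\item $\ev_{w_1}^*(\psi)$ has length $l-O(1)$.
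\end{itemize}
Hence $\Sel_l\subseteq\Sel_l(w_1)\subseteq\Sel_l^+(w_1)$, and by \eqref{eq:plus} all three groups have length $l+O(1)$. Since $\phi\in\Sel_l(w_1)$, its dual Selmer group contains a class $\psi'$ of length $l-O(1)$.

\smallskip
\emph{The second prime.} Choose $w_2$ detecting $\phi$, $\psi$ and $\psi'$, with $\rho(\sigma_{w_2})\equiv(\theta,q)$ modulo $\cG_{n+l}$. As $\psi$ is detected, \eqref{eq:plus} now gives
\begin{equation}\label{eq:both}
\len\big(\Sel_l^+(w_i)/\Sel_l\big)=O(1)\qquad(i=1,2).
\end{equation}
As $\phi$ and $\psi'$ are detected, \eqref{eq:drop} shows that the Selmer group has length $O(1)$ after both primes are adjoined. So all the dual Selmer groups are then killed by $\varpi^e$, with $e=O(1)$. For large $l$, Proposition \ref{prop:newton} gives a rigid datum $\rho'$ on $T\cup\{w_1,w_2\}$ with $\rho'\equiv\rho\pmod{\varpi^{n-e}}$. It is ramified at every root prime where $\rho$ is.

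\smallskip
\emph{Ramification.} Write $\rho'\equiv\exp(\varpi^{n-e}\widetilde\xi)\rho\pmod{\varpi^{n-e+l}}$, and let $\xi$ be the $\fa$-component of the cocycle $\widetilde\xi$. By the definition of depth, $\xi$ satisfies the local conditions at $T$ and at $w_2$. At $w_1$, let $\xi_1$ be the unramified cocycle with $\xi_1(\sigma_{w_1})=X_1$. There $\rho\equiv\exp(\varpi^n\xi_1)x_{w_1}\pmod{\varpi^{n+l}}$, so
\begin{equation}\label{eq:w1}
\xi|_{\Gamma_{w_1}}+\varpi^e\xi_1\in Z_{x_{w_1}}/\varpi^l.
\end{equation}
Suppose $\rho'$ is unramified at one of $w_1,w_2$, and let $w_i$ be the other. Then $\xi\in\Sel_l^+(w_i)$. By \eqref{eq:both}, we have $\varpi^{e'}\xi\in\Sel_l$ for some $e'=O(1)$, so $\varpi^{e'}\xi$ is zero on $\Gamma_{w_1}$. Now \eqref{eq:w1} and \eqref{eq:Zw} give $\varpi^{e+e'}\alpha'(X_1)=0$ in $\cO/\varpi^l$. This is false for large $l$.

So $\rho'$ is ramified at both new primes. It has fewer unramified root primes than the datum we began with, a contradiction.
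\end{proof}

\subsection{Proof of Theorem \ref{A}}\label{sec:proofA}

Take the datum of Theorem \ref{thm:force}. Compose it with \eqref{eq:back}, and pass from $G_1$ to $G$ by Proposition \ref{prop:red}. This gives a lift $\rho:\Gamma_{F,T}\to G(\cO')$ of $\rbar$ with multiplier $\mu$. Its adjoint representation is obtained from $\fh_E$ by extension of scalars.

For $v\in S$, the restriction $\rho|_{\Gamma_v}$ is a $\widehat{G^\der}(\cO')$-conjugate of a point of $\mathcal U_v$. So $\rho$ is geometric, (3) holds, and (1) holds on $S$. This also gives (1) and (2) at the prime added in Proposition \ref{prop:red}. At the remaining primes $\rho$ is ramified by construction, and it is formally smooth by Lemma \ref{lem:smooth} and Proposition \ref{prop:BG}. Finally, the adjoint image contains $\Ad(\Hh(\cO))$. So the identity component of the Zariski closure of the image of $\rho$ surjects onto the adjoint group of $G^0$, and therefore contains $G^\der$. \qed

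\section{Vanishing of Selmer groups}

Recall that $H^1_g(\Gamma_{F,T},V)$ consists of the classes that become trivial in $H^1(\Gamma_v,V\otimes_{\Q_p}B_{\mathrm{dR}})$ for all $v\mid p$. No condition is imposed at the other places of $T$.

\begin{thm}\label{thm:BK}
The lift constructed in \S\ref{sec:proofA} satisfies $H^1_g(\Gamma_{F,T},\rho(\fg^\der)[1/p])=0$.
\end{thm}

\begin{proof}
The datum is rigid, so it suffices to show that $Z_{x_v}\otimes E=Z^1_g(\Gamma_v,\fh_E)$ for all $v\in T$. For $v\in S$ this was noted after \eqref{eq:rank}. For any other $v\in T$, Lemma \ref{lem:smooth} and local duality give $H^2(\Gamma_v,\fh_E)=0$. By the local Euler characteristic formula, $Z^1(\Gamma_v,\fh_E)$ then has dimension $\dim H$, which is the rank of $Z_{x_v}$.
\end{proof}

We end with the application to modular forms. It was proved in \cite[Theorem B]{FKP22}, except when the ratio of the subrepresentation to the quotient is the inverse of the mod $p$ cyclotomic character $\overline\kappa$.

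\begin{cor}\label{cor:GL2}
Let $p\ge5$, and let $\rbar:\Gamma_\Q\to\GL_2(k)$ be odd and reducible. Then, after extending $k$, the representation $\rbar$ is the reduction of a stable lattice in the $p$-adic representation of a cuspidal newform.
\end{cor}

\begin{proof}
Local lifts exist at primes different from $p$ by \cite[\S2.4.4]{CHT08}. At $p$ there is a crystalline lift with distinct Hodge--Tate weights by \cite[Theorem 6.4.4]{EG23}. Write $[\,\cdot\,]$ for Teichm\"uller lifts. Twisting by a power of $\kappa/[\overline\kappa]$, we get a de Rham lift with the weights of $1\oplus\kappa^{a}$, for some $a\ge1$. Put $\mu=(\kappa/[\overline\kappa])^{a}[\det\rbar]$. Each character $\mu/\det\rho_v$ is residually trivial and has finite image on inertia. Twisting $\rho_v$ by its residually trivial square root, we obtain Assumptions \ref{ass}.

Theorem \ref{A} gives an irreducible, odd geometric lift with these weights. By Pan's theorem \cite{Pan22}, for $p\ge5$ an irreducible, odd, residually reducible geometric representation of $\Gamma_\Q$ with distinct Hodge--Tate weights comes from a cuspidal eigenform up to twist. With our weights no Tate twist is needed.
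\end{proof}

\appendix

\section{Lemmas}

Throughout, $H$ is split semisimple and $\pi_1(H)$ has order prime to $p$.

\begin{lem}\label{lem:comm}
Over a complete discrete valuation ring $R$ with finite residue field of characteristic $p$, we have $H_{4n}\subseteq[H_n,H_n]$ for $n\ge1$. In particular, a closed subgroup of $H_1$ that surjects onto $H_1/H_4$ equals $H_1$.
\end{lem}

\begin{proof}
For $a=1+\varpi^n$ or $a=1+\varpi^{n+1}$, the element $a^2-1$ has valuation at most $2n+1$. Since $[\alpha^\vee(a),u_\alpha(x)]=u_\alpha((a^2-1)x)$, the commutator subgroup contains $u_\alpha(\varpi^{3n+1}R)$. Reading \eqref{eq:sl2} in the abelianization of $H_n$, with $x=\varpi^n$ and $y\in\varpi^{n+1}R$, we see that it also contains $\alpha^\vee(1+\varpi^{2n+1}R)$. These elements generate a group containing $H_{3n+1}$, because the coroots span a sublattice of index prime to $p$. The last assertion is the Frattini argument for the pro-$p$ group $H_1$.
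\end{proof}

The next lemma is a version in families of \cite[Proposition 4.7]{FKP21}.

\begin{lem}\label{lem:depth}
Let $\cM\subseteq H(\cO)^g$ be a compact $E$-analytic submanifold with a submersion to a manifold, possibly a point. For $x\in\cM$, let $Z_x\subseteq\fh^g$ be the lattice of integral tangent vectors to the fibre through $x$. For each $l$ there is $n_0\ge l$ such that the following holds for all $x\in\cM$ and $n\ge n_0$. The points $x'$ in the fibre of $x$ with $x'\equiv x\pmod{\varpi^n}$ reduce modulo $\varpi^{n+l}$ to exactly $\exp(\varpi^nZ_x)x$, and they satisfy $Z_{x'}/\varpi^l=Z_x/\varpi^l$.
\end{lem}

\begin{proof}
By compactness it suffices to work near one point $x_0$. Choose integral coordinates on its residue disc, centred at $x_0$, in which the saturated lattice $Z_{x_0}$ is spanned by the first $d$ basis vectors. By the implicit function theorem, the fibres near $x_0$ are the graphs of an analytic family of functions $f$ of the first $d$ coordinates, and the derivative of $f$ vanishes at $x_0$. On a small enough neighbourhood, all functions of the family satisfy $\|f(a')-f(a)\|\le|\varpi|^l\,\|a'-a\|$. Both assertions follow.
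\end{proof}

\begin{lem}\label{lem:heis}
Every central element $c\in H(\overline\Z_p)$ of $p$-power order is a commutator of two elements of $\Hh(\overline\Z_p)$ of $p$-power order.
\end{lem}

\begin{proof}
Let $a$ be a lift of finite order of a Coxeter element of the Weyl group of $\bT_0$. The map $b\mapsto[a,b]$ is an isogeny of $\bT_0$, so $c=[a,b]$ for some $b$ of finite order. The group $\langle a,b\rangle$ is finite and nilpotent, so we may replace $a$ and $b$ by their $p$-parts. The reduction of this $p$-group lies in the unipotent radical of a Borel subgroup, which after conjugation we take to be the standard one. Then $a$ and $b$ lie in the big cell, with residually trivial components in the torus and in the negative root groups. Conjugate by $\lambda(y)$, where $\lambda$ is strictly dominant and $y\in\overline\Z_p$ has sufficiently small positive valuation. All components then become residually trivial.
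\end{proof}

\end{document}
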